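# The Smoothness Threshold for Resampling Based Conditional Independence Testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine how much smoothness is needed to calibrate an arbitrary statistic for the hypothesis $X\perp\!\!\!\perp Y\mid Z$ by resampling, when the law of $X\mid Z$ is unknown. For $X$ and $Z$ of dimensions $d_X$ and $d_Z$, the critical Hölder exponent of the conditional log-density is
$$s^*=\frac{d_Z}{2}+d_X\Big(\frac12-\frac1{d_Z}\Big)_+ .$$
Above $s^*$ we construct a permutation scheme that asymptotically controls the Type I error of every statistic, uniformly over the null, and attains the same local power envelope as the oracle conditional randomization test. It estimates nothing, needs no knowledge of the smoothness, and generates each copy in nearly linear time. When both $X\mid Z$ and $Y\mid Z$ are below their thresholds we prove that no such scheme exists: any resampling method that is valid for all statistics is powerless, with every statistic, against some alternative at distance $n^{-1/2+c}$ from the null. For $d_Z\ge3$ the threshold is strictly larger than the smoothness that suffices for root-$n$ testing by other means. As an application we obtain a valid and consistent calibration of the conditional ball divergence.

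## 1 Introduction

Graphical modeling, causal discovery and variable selection all rest on deciding whether two random vectors are independent given a third. The task is to test
$$H_0: X\perp\!\!\!\perp Y\mid Z\quad\text{versus}\quad H_1: X\not\perp\!\!\!\perp Y\mid Z \tag{1.1}$$
from i.i.d. observations $\mathcal D_0=\{(X_i,Y_i,Z_i)\}_{1\le i\le n}$. For continuous $Z$ some assumption is unavoidable. Shah and Peters [27] showed that a test with uniform level has no power, and Sutherland [28] showed that even pointwise level is incompatible with consistency against all alternatives. The usual nonparametric assumption is smoothness of the conditional laws [21].

Many statistics are available for (1.1), based on kernels [31], distances [29], nearest neighbors [3] and the ball divergence [4]. Their null distributions are hard to approximate, so they are commonly calibrated by resampling. For unconditional independence, permutations make every statistic valid. The conditional randomization test (CRT) [10] does the same for (1.1), but it requires the law of $X\mid Z$.

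There are three main approaches to removing this requirement. The first resamples from an estimated law. The error for a general statistic is then bounded by a total variation distance between $n$-fold products [6], which in nonparametric models calls for an auxiliary sample much larger than $n$, although particular statistics are more robust [22]. The second conditions on an exactly or approximately sufficient statistic [26, 15, 5, 30, 8], and has been developed for parametric models. The third resamples among observations with nearby values of $Z$. Kim et al. [17] and Chen, Hore and Barber [11] bound the Type I error of local permutations for statistics that are symmetric within bins. Their general bounds use at most first-order smoothness, and when a positive fraction of the sample is permuted they give nothing for $d_Z\ge4$. Banerjee, Bhattacharya and Ghosh [4] note how little is known about the local bootstrap [24], and propose a local wild bootstrap with the aim of obtaining a total variation guarantee together with consistency (see Remark 2).

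All of this work is directed at one question: when does conditional independence have an analogue of the permutation test, a resampling scheme that is valid for every statistic and costs no power? In this paper we answer it for Hölder classes, at every smoothness other than the critical one.

- In Section 3 we introduce *balanced local permutations*, which shuffle $X$ among neighbors in $Z$ while keeping a collection of moments nearly fixed. We give a finite-sample bound on the Type I error (Theorem 3.1), and show that it vanishes uniformly when $s>s^*$ (Theorem 3.2). Nothing is assumed about the law of $(Y,Z)$.

- In Section 3.3 we show that the copies can be coupled with those of the oracle CRT, and that the scheme attains the Neyman–Pearson local power (Theorem 3.3). In particular, it makes the conditional ball divergence test valid and consistent (Corollary 3.1).

- In Section 4 we prove the converse (Theorem 4.1). It applies to every way of generating copies, including bootstraps and generative models, and the copies may alter $X$, $Y$ and $Z$. We also show that for $d_Z\ge 3$ the obstruction is specific to resampling (Proposition 4.1).

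Section 5 lists open problems. The proofs are given in the Appendix.

## 2 Valid and Efficient Resampling

Let $X\in[0,1]^{d_X}$ and $Z\in[0,1]^{d_Z}$ with $d_X,d_Z\ge1$, and put $D=d_X+d_Z$. Unless stated otherwise, $Y$ takes values in any standard Borel space. Let $\mathcal H^s(L)$ be the set of functions whose partial derivatives of order at most $k=\lceil s\rceil-1$ are bounded by $L$, and whose derivatives of order $k$ are $(s-k)$-Hölder with constant $L$.

**Definition 1.** The class $\mathcal P_X(s,L)$ consists of the laws of $(X,Y,Z)$ such that
$$P_{X|Z=z}(\mathrm dx)=p(x|z)\,\nu(\mathrm dx),\qquad p(x|z)=\exp\{\ell(x,z)-b(z)\},\tag{2.1}$$
for some probability measure $\nu$ and some $\ell\in\mathcal H^s(L)$, where $b(z)$ is the normalizing constant. For $Y\in[0,1]^{d_Y}$, the class $\mathcal P_Y(s,L)$ is defined symmetrically.

A *resampler* is a sequence of Markov kernels which, given $\mathcal D_0$, produce $M=M_n\geq 1$ data sets $\mathcal D_1,\dots,\mathcal D_M$ of size $n$ in the same sample space. Any measurable real statistic $T$ then has the $p$-value
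$$p_T=\frac{1+\sum_{j=1}^M\mathbf 1\{T(\mathcal D_j)\ge T(\mathcal D_0)\}}{1+M}.$$

**Definition 2.** A resampler is *valid* over a class $\mathcal P$ if, for every $\alpha\in(0,1)$,
$$\limsup_{n\to\infty}\ \sup_{P\in\mathcal P\cap H_0}\ \sup_T\ \mathbb P_P(p_T\le\alpha)\le\alpha .$$

Equivalently, every sequence of statistics gives a test with uniform asymptotic level $\alpha$. Validity alone is easy, since one may return the data unchanged, so we also need a notion of power.

For a law $Q$, let $Q_0$ be the conditionally independent law with the same $(X,Z)$ and $(Y,Z)$ marginals. If $Q\ll Q_0$, write
$$g=\frac{\mathrm dQ}{\mathrm dQ_0}-1,\qquad \gamma(Q)=\|g\|_{L^2(Q_0)},$$
and let $\mathcal Q(B)$ be the set of laws with $0<\|g\|_\infty\le B\gamma(Q)<\infty$. Let $\Phi$ be the standard normal distribution function and $z_\alpha=\Phi^{-1}(1-\alpha)$. By the usual expansion of the likelihood ratio, the most powerful level $\alpha$ test of $Q_0^n$ against $Q^n$ has power $\Phi(\sqrt n\gamma(Q)-z_\alpha)+o(1)$, uniformly over $\mathcal Q(B)$. No valid test, the oracle CRT included, can do better.

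**Definition 3.** A resampler is *efficient* over $\mathcal P$ if, for every $\alpha\in(0,1)$ and $B\ge1$,
$$\liminf_{n\to\infty}\ \inf_{Q\in\mathcal P\cap\mathcal Q(B)}\Big\{\sup_T\mathbb P_Q(p_T\le\alpha)-\Phi\big(\sqrt n\gamma(Q)-z_\alpha\big)\Big\}\ge0 .$$

Thus an analyst who chooses the right statistic loses nothing by using the resampler. Finally, define
$$\lambda(s)=\frac{\min(s,1)}{d_Z}+\frac{(s-1)_+}{D},\qquad s^*(d_X)=\frac{d_Z}2+d_X\Big(\frac12-\frac1{d_Z}\Big)_+ .$$
The function $\lambda$ is strictly increasing and equals $1/2$ at $s^*(d_X)$.

## 3 Balanced Local Permutation Tests

### 3.1 The Algorithm

The algorithm takes disjoint blocks $\mathcal B_1,\dots,\mathcal B_N\subseteq\{1,\dots,n\}$, chosen using only $Z_1,\dots,Z_n$, and a feature map $\Psi(x,z)$ with values in a Euclidean space. For $\mathbf x=(x_1,\dots,x_n)$, write $\Psi_n(\mathbf x)=\sum_i\Psi(x_i,Z_i)$, and let $\mathbf X=(X_1,\dots,X_n)$.

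- Draw a standard Gaussian vector $W$, and set $S=\Psi_n(\mathbf X)+W$.

- To *update* a block, permute the entries of the current vector $\mathbf x$ in that block uniformly at random, obtaining $\mathbf x'$. Accept $\mathbf x'$ with probability
$$\min\Big\{1,\ \exp\Big(\tfrac12\|S-\Psi_n(\mathbf x)\|^2-\tfrac12\|S-\Psi_n(\mathbf x')\|^2\Big)\Big\},$$
and otherwise keep $\mathbf x$.

- Starting from $\mathbf X$, update $\mathcal B_N,\dots,\mathcal B_1$ in this order, and call the result the *hub*.

- Independently for $1\le j\le M$, start from the hub and update $\mathcal B_1,\dots,\mathcal B_N$ to obtain $\mathbf X^{(j)}$. Set $\mathcal D_j=\{(X_i^{(j)},Y_i,Z_i)\}_{1\le i\le n}$.

We call each pass through the blocks a *sweep*. Let $i\sim i'$ mean that $i$ and $i'$ lie in the same block. For a vector $\beta$, put $R=\ell-\langle\beta,\Psi\rangle$ and
$$\kappa=\max_{i\sim i'}\sup_x|R(x,Z_i)-R(x,Z_{i'})|,\qquad \Delta=\max_k|\mathcal B_k|\cdot\max_{i\sim i'}\sup_x\|\Psi(x,Z_i)-\Psi(x,Z_{i'})\| .$$
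The following result needs no smoothness, and $\beta$ appears only in the analysis.

**Theorem 3.1.** *Suppose (2.1) holds for some measurable $\ell$. Fix any $\beta$ and let $\epsilon_n=\frac12(\|\beta\|+\sqrt n\,\kappa)$. Conditionally on $Z_1,\dots,Z_n$, the following hold.*

1. *Under $H_0$, $\mathbb P(p_T\le\alpha)\le\alpha+\epsilon_n$ for all $T$, $M$ and $\alpha$.*
2. *Under $H_0$ or $H_1$, the expected fraction of rejected proposals in each sweep is at most $\epsilon_n+\Delta(1+\|\beta\|+\Delta)$.*

The proof is given in Appendix A. The second part is what gives power. If $\epsilon_n$ and $\Delta$ are small, then almost every proposal is accepted, so a single sweep is enough and no mixing time bound is needed. The few rejections are what remove the bias of plain local permutation.

**Remark 1.** Conditioning a permutation test on a sufficient statistic goes back to Rosenbaum [26], and conditioning on covariate balance is studied in [9]. Adding noise to the conditioning statistic is the idea of Barber and Janson [5]. The hub construction is due to Besag and Clifford [7], and is used in [6, 5]. The way many small moves are kept in balance resembles the self-balancing walk [1] and kernel thinning [12]. The new point is that local moves allow the noise to be so small that no estimate of $\beta$ is required.

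### 3.2 Type I Error

Let $m=\lceil\log n\rceil$. Let $u$ and $h=2^{-J}$ be the smallest powers of two with $u^{-d_Z}\le n/m^2$ and $h^{-D}\le n/m^2$, so that $u\le h$. We make the following choices.

**(A1)** Partition $[0,1]^{d_Z}$ into dyadic cubes of side $u$. In each cube, list the indices of the observations in increasing order and cut the list into blocks of size $m$. The leftover indices, at most $mu^{-d_Z}\le n/m$ in total, are not moved.

**(A2)** For $0\le j\le J$, each dyadic cube $A\subseteq[0,1]^D$ of side $2^{-j}$ with lowest corner $v_A$, and each multi-index $a$ with $|a|\le m$, include the feature
$$\Psi_{A,a}(v)=\frac{2^{-j}}{u\,m^{D+3}}\,\big(2^j(v-v_A)\big)^a\,\mathbf 1\{v\in A\},\qquad v=(x,z).$$

These choices depend only on $n$ and the dimensions. Each point has $O(m^{D+1})$ nonzero features, so all the copies are generated in $O(Mn(\log n)^{D+1})$ operations.

**Theorem 3.2.** *Let $s>s^*(d_X)$, and use (A1) and (A2). For all large $n$, all $P\in\mathcal P_X(s,L)\cap H_0$, and all $T$, $M$ and $\alpha$,*
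$$\mathbb P_P(p_T\le\alpha)\le\alpha+C(\log n)^C\big(n^{1/2-\lambda(s)}+n^{-1/d_Z}\big),$$
*where $C$ depends only on $s,L,d_X,d_Z$. In particular, the resampler is valid over $\mathcal P_X(s,L)$.*

The proof is given in Appendix B. For $s>1$ the exponent arises from two scales. A permutation moves each point by about $n^{-1/d_Z}$. Balancing removes the part of $\ell$ that is visible at resolution $n^{-1/D}$, and leaves a remainder with gradient of order $n^{-(s-1)/D}$. The product of these two quantities must be smaller than $n^{-1/2}$. A related combination of close pairs and gradient corrections appears in variance estimation [2].

### 3.3 Power

**Theorem 3.3.** *Let $s>s^*(d_X)$, and use (A1) and (A2).*

1. *Fix $Q\in\mathcal P_X(s,L)$ with $Q\ll Q_0$. There is a coupling with an oracle CRT copy $\mathbf X^*$, whose entries given $\{(Y_i,Z_i)\}_{i\le n}$ are independent with laws $Q_{X|Z=Z_i}$, such that $\mathbb E\,\#\{i:X_i^{(1)}\ne X_i^*\}=o(n)$.*
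2. *If $M\to\infty$, then the resampler is efficient over $\mathcal P_X(s,L)$. The envelope is attained by $T=\sum_i g(X_i,Y_i,Z_i)$.*

The first part transfers consistency from the CRT to any statistic that changes by $O(1/n)$ when one $X_i$ is changed. We illustrate this with the conditional ball divergence estimate of [4],
$$\hat\zeta_n=\frac1n\sum_{k=1}^n\Theta^2\big(\tilde P_{X|Y_k,Z_k},\tilde P_{X|Z_k}\big).$$
Here $Y\in\mathbb R^{d_Y}$ and $\Theta^2$ is the ball divergence [23]. The two measures are Nadaraya–Watson weighted empirical laws of $X_1,\dots,X_n$, with kernel $K$ and bandwidths $h_1$ and $h_2$, respectively.

**Corollary 3.1.** *Suppose $K\ge0$ is bounded, compactly supported, and bounded away from zero near the origin. Suppose $h_1,h_2\to0$, $nh_1^{d_Y+d_Z}\to\infty$, $nh_2^{d_Z}\to\infty$, and $M+1\ge1/\alpha$. If $s>s^*(d_X)$, then the test $\mathbf 1\{p_{\hat\zeta_n}\le\alpha\}$ has uniform asymptotic level $\alpha$ over $\mathcal P_X(s,L)$. It is consistent against every alternative in this class that has a Lebesgue density.*

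Both results are proved in Appendix C.

**Remark 2.** Theorem 4.1 of [4], in the July 2024 version, asserts consistency of the local wild bootstrap for any bandwidth with $nh_0^2\to0$. This cannot hold in that generality. With the point mass weights allowed there, a copy replaces $X_i$ by $X_i$ plus Gaussian noise of size $h_0$. The statistic $\hat\zeta_n$ depends on the $X_i$ only through the ordering of their pairwise distances. Hence, for fixed $M$ and $h_0\to0$ fast enough, the $p$-value equals one with probability tending to one. Corollary 3.1 supplies a calibration with the intended properties.

## 4 Limits of Resampling

In this section $Y\in[0,1]^{d_Y}$ with $d_Y\ge1$, and $\mathcal P=\mathcal P_X(s_X,L)\cap\mathcal P_Y(s_Y,L)$.

**Theorem 4.1.** *Suppose $s_X<s^*(d_X)$ and $s_Y<s^*(d_Y)$. There are constants $c_0>0$ and $B$ and, for large $n$, finite sets $\mathcal N_n\subset\mathcal P\cap H_0$ and $\mathcal A_n\subset\mathcal P\cap\mathcal Q(B)$, with the following properties.*

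1. *All these laws have smooth positive densities and uniform $Z$, and $\gamma(Q)\ge n^{-1/2+c_0}$ for every $Q\in\mathcal A_n$.*
2. *For every resampler and all $\alpha,\vartheta>0$,*
$$\min_{Q\in\mathcal A_n}\sup_T\mathbb P_Q(p_T\le\alpha)\ \le\ \max_{P\in\mathcal N_n}\sup_T\mathbb P_P(p_T\le\alpha+\vartheta)+o(1),$$
*where the $o(1)$ term does not depend on the resampler or on $M$.*

The proof is given in Appendix D. It shows that each copy either fits the true null law visibly worse than the data, or nearly coincides with the data. Copies of the first kind damage validity, and copies of the second kind give no power.

Against $\mathcal A_n$ the Neyman–Pearson power tends to one, whereas a valid resampler has worst-case power at most $\alpha+o(1)$. Combining this with Theorems 3.2 and 3.3, applied to $X$ or to $Y$, gives the threshold.

**Corollary 4.1.** *A resampler that is both valid and efficient over $\mathcal P$ exists if $s_X>s^*(d_X)$ or $s_Y>s^*(d_Y)$. No such resampler exists if $s_X<s^*(d_X)$ and $s_Y<s^*(d_Y)$.*

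In particular, resampling that is valid for all statistics cannot be doubly robust: the smoothness of $X\mid Z$ and that of $Y\mid Z$ do not add up. This does not contradict the product bounds in [17, 11], which restrict the statistic.

The next result shows that Theorem 4.1 is not a consequence of the hardness of testing. It uses a standard second-order $U$-statistic, as in Robins et al. [25].

**Proposition 4.1.** *Let $s>d_Z/2$, and let $\mathcal U$ be the set of laws in $\mathcal P_X(s,L)$ with uniform $Z$. For large $n$ and each $Q\in\mathcal U\cap\mathcal Q(B)$, there is a test with level $\alpha$ over $\mathcal U\cap H_0$ whose Type II error at $Q$ is at most $C/(n\gamma(Q)^2)$. The constant $C$ does not depend on $Q$ or $n$.*

Suppose $d_Z\ge3$, $d_Z/2<s_X<s^*(d_X)$ and $s_Y<s^*(d_Y)$. Then each alternative in $\mathcal A_n$ is detected by a test with level $\alpha$ over $\mathcal U\cap H_0$. Yet a resampler that is valid over the same class misses one of them with every statistic. The width of this gap grows linearly with $d_X$.

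## 5 Extensions and Future Directions

We have located the smoothness at which conditional independence acquires an analogue of the permutation test. The boundary case $s=s^*$ remains open. Below the threshold we show that a power of $n$ is lost, but we do not determine the best exponent.

The guarantees for (A1) and (A2) are asymptotic. The logarithmic factors were chosen to keep the proofs short, and we have not studied tuning in finite samples. Theorem 3.1 applies to any blocks and features, so it can also be used for additive or other structured models of $X\mid Z$. Finding the sharp thresholds for such models, and for unbounded supports, is a natural next step.

## Appendix

Throughout, $n$ is large and $C$ denotes a constant that does not depend on $n$ and may change from line to line. We write $\mathbf Y$ and $\mathbf Z$ for the vectors of observations, and $\Pi$ for the group of permutations that preserve every block and fix the remaining indices.

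## A Proof of Theorem 3.1

Condition on $\mathbf Z$. If $i$ lies in a block, let $Z_i^\circ$ be the $Z$-value of the first index in that block. Otherwise let $Z_i^\circ=Z_i$. Define densities with respect to $\nu$ by
$$\tilde p_i(x)\propto\exp\{\langle\beta,\Psi(x,Z_i)\rangle+R(x,Z_i^\circ)\}.$$
Up to an additive constant, $\log\{\tilde p_i(x)/p(x|Z_i)\}$ lies in $[-\kappa,\kappa]$. Hoeffding's lemma therefore gives $\mathrm{KL}(p(\cdot|Z_i)\,\|\,\tilde p_i)\le\kappa^2/2$.

Let $\tilde{\mathbb P}$ be the law under which $\mathbf X\sim\prod_i\tilde p_i$ and, independently, $W\sim N(\beta,I)$, with the rest of the algorithm unchanged. By Pinsker's inequality, the laws of $(\mathbf X,W)$ satisfy
$$\mathrm{TV}(\mathbb P,\tilde{\mathbb P})\le\tfrac12\big(n\kappa^2+\|\beta\|^2\big)^{1/2}\le\epsilon_n .\tag{A.1}$$
Under $\tilde{\mathbb P}$, the joint density of $(\mathbf X,S)$ is proportional to
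$$\exp\Big\{\langle\beta,\Psi_n(\mathbf x)\rangle+\sum_iR(x_i,Z_i^\circ)-\tfrac12\|S-\Psi_n(\mathbf x)-\beta\|^2\Big\}.$$
On expanding the square, the term $\langle\beta,\Psi_n(\mathbf x)\rangle$ cancels. Hence the law of $\mathbf X$ given $S$ is proportional to
$$\exp\{-\tfrac12\|S-\Psi_n(\mathbf x)\|^2\}\cdot\exp\Big\{\sum_iR(x_i,Z_i^\circ)\Big\}\,\nu^n(\mathrm d\mathbf x).\tag{A.2}$$
The measure following the first factor is invariant under $\Pi$. Thus each block update is a Metropolis step that is reversible for (A.2).

(1) The backward sweep is the time reversal of the forward sweep. So under $\tilde{\mathbb P}$, given $S$ and the hub, the vectors $\mathbf X,\mathbf X^{(1)},\dots,\mathbf X^{(M)}$ are i.i.d. Under $H_0$, the vector $\mathbf Y$ is independent of all of these given $\mathbf Z$, and we give it the same conditional law under $\tilde{\mathbb P}$. Then $\mathcal D_0,\dots,\mathcal D_M$ are exchangeable under $\tilde{\mathbb P}$, so $\tilde{\mathbb P}(p_T\le\alpha)\le\alpha$. Now apply (A.1).

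(2) The algorithm does not use $\mathbf Y$, so the hypothesis plays no role. Under $\tilde{\mathbb P}$, every update preserves the joint law of the current vector $\mathbf x$ and $S$. Hence, before each update, $W'=S-\Psi_n(\mathbf x)$ has law $N(\beta,I)$ and is independent of $\mathbf x$ and of the proposed permutation $\pi$. The proposed change is
$$\delta=\Psi_n(\mathbf x')-\Psi_n(\mathbf x)=\sum_{i\in\mathcal B_k}\big\{\Psi(x_{\pi(i)},Z_i)-\Psi(x_{\pi(i)},Z_{\pi(i)})\big\},$$
so $\|\delta\|\le\Delta$. The logarithm of the acceptance ratio is $\langle W',\delta\rangle-\|\delta\|^2/2$. The probability of rejection is therefore at most
$$\tilde{\mathbb E}|\langle W',\delta\rangle|+\Delta^2/2\le\Delta(1+\|\beta\|+\Delta).$$
The fraction of rejections lies in $[0,1]$, so (A.1) completes the proof. $\square$

## B Proof of Theorem 3.2

Let $i\sim i'$. Since $u\le h$ and the grids are dyadic, the points $(x,Z_i)$ and $(x,Z_{i'})$ lie in the same cube at each level $j\le J$. Their coordinates differ by at most $u$. So each of the at most $(J+1)(m+1)^D$ active features differs between the two points by at most $m\cdot m^{-(D+3)}$. This gives
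$$\Delta\le m^2\cdot m^{-(D+3)}\{(J+1)(m+1)^D\}^{1/2}\le C/m.\tag{B.1}$$

If $s\le1$, take $\beta=0$. Then $\kappa\le Cu^s$.

If $s>1$, let $\ell_j$ be the function that equals, on each cube $A$ of level $j$, the Taylor polynomial of $\ell$ of degree $\lceil s\rceil-1$ at $v_A$. Set $\ell_{-1}=0$. By Taylor's theorem, the derivative of order $a$ of $\ell_j-\ell_{j-1}$ at $v_A$ is bounded by $C2^{-j(s-|a|)}$. So on $A$ this polynomial has coefficients bounded by $C2^{-js}$ in the monomials $(2^j(v-v_A))^a$.

Summing over $j$ gives $\ell_J=\langle\beta,\Psi\rangle$, where each cube carries a bounded number of nonzero coefficients and $|\beta_{A,a}|\le Cm^{D+3}u\,2^{j(1-s)}$. Since $h^{-D}\le n$,
$$\|\beta\|^2\le Cm^{2D+6}u^2\sum_{j=0}^J2^{j(D+2-2s)}\le Cm^{2D+7}u^2\big(1+nh^{2s-2}\big).$$
Inside each cube of level $J$, the gradient of $R=\ell-\ell_J$ is bounded by $Ch^{s-1}$. Hence $\kappa\le Cuh^{s-1}$.

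Finally, $u\le2(m^2/n)^{1/d_Z}$ and $h\le2(m^2/n)^{1/D}$. In both cases, for every $\mathbf Z$,
$$\epsilon_n\le C(\log n)^C\big(n^{1/2-\lambda(s)}+n^{-1/d_Z}\big).\tag{B.2}$$
The result follows from Theorem 3.1 (1). $\square$

## C Proofs from Section 3.3

Let $t=\min(s,1)$. From (2.1), $p(x|z)\le e^{2L}$, and
$$\mathrm{TV}(P_{X|Z=Z_i},P_{X|Z=Z_{i'}})\le Cu^t\quad\text{whenever } i\sim i'.\tag{C.1}$$

**Lemma C.1.** *Under the assumptions of Theorem 3.3, the following hold uniformly over $\mathcal P_X(s,L)$.*

1. *Given $\mathbf Z$, there are independent uniform elements $\pi_1,\pi_2$ of $\Pi$, independent of the data, with $\mathbb E\,\#\{i:X_i^{(j)}\ne X_{\pi_j(i)}\}=o(n)$ for $j=1,2$.*
2. *Let $X',X'',X'''$ be i.i.d. from $P_{X|Z}$ given $Z$. Uniformly over measurable $F$ with $|F|\le1$,*
$$\mathbb E\Big|\frac1n\sum_iF(X_i,X_i^{(1)},X_i^{(2)},Z_i)-\mathbb EF(X',X'',X''',Z)\Big|\to0.$$

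*Proof.* Let $\tau_0\in\Pi$ consist of all the proposals of the backward sweep, and $\tau_j$ of those of the $j$-th forward sweep. Put $\pi_j=\tau_0\circ\tau_j$. These permutations are independent and uniform. On a block where both proposals are accepted, $X_i^{(j)}=X_{\pi_j(i)}$. So (1) follows from Theorem 3.1 (2), (B.1) and (B.2).

For (2), by (1) we may replace $X_i^{(j)}$ with $X_{\pi_j(i)}$. Given $\mathbf Z$, the blocks are independent, so the average has conditional variance at most $m/n$. For $i$ in a block, the indices $i,\pi_1(i),\pi_2(i)$ are distinct with probability at least $1-3/m$. By (C.1), the conditional mean of the $i$-th term is then within $C(u^t+1/m)$ of $\bar F(Z_i)$, where $\bar F(Z)=\mathbb E[F(X',X'',X''',Z)\mid Z]$. At most $n/m$ indices lie outside the blocks, and $n^{-1}\sum_i\bar F(Z_i)$ has variance at most $1/n$. $\square$

### C.1 Proof of Theorem 3.3 (1)

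By Lemma C.1 (1), it suffices to couple $(X_{\pi(i)})_{i\le n}$ with $\mathbf X^*$, for uniform $\pi\in\Pi$. We use a sequential coupling, as in [20].

Put $r=1+g$. Given $(\mathbf Y,\mathbf Z)$, the $X_j$ are independent with densities $q_j=p(\cdot|Z_j)\,r(\cdot,Y_j,Z_j)$. In each block, reveal the pairs $(\pi(i),X_{\pi(i)})$ one at a time. Given the past, $X_{\pi(i)}$ has density $|I|^{-1}\sum_{j\in I}q_j$, where $I$ is the set of unused indices in the block. Couple it maximally with $X_i^*\sim p(\cdot|Z_i)$. For indices outside the blocks, draw $X_i^*$ independently. Each $X_i^*$ has law $p(\cdot|Z_i)$ given the past, so $\mathbf X^*$ is an oracle copy.

Given $\mathbf Z$, the set $I$ is independent of $\mathbf Y$, and the $q_j$ are independent with means $p(\cdot|Z_j)$. For $A>0$, write $r=\min(r,A)+(r-A)_+$. Bound the first part by its standard deviation and the second by its mean. Together with (C.1), this gives
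$$\mathbb P(X_{\pi(i)}\ne X_i^*\mid\mathbf Z,I)\le Cu^t+\frac{e^{2L}A}{2\sqrt{|I|}}+\frac1{|I|}\sum_{j\in I}\mathbb E_{Q_0}[(r-A)_+\mid Z=Z_j].$$
In each block $|I|$ runs from $m$ to $1$, and $I$ is a uniform subset of its size. So the expected fraction of disagreements is at most
$$1/m+Cu^t+e^{2L}A/\sqrt m+\mathbb E_{Q_0}(r-A)_+ .$$
Let $n\to\infty$ and then $A\to\infty$. $\square$

### C.2 Proof of Theorem 3.3 (2)

It suffices to consider a sequence $Q=Q_n\in\mathcal P_X(s,L)\cap\mathcal Q(B)$ along which $\sqrt n\gamma\to\mu\in[0,\infty]$, where $\gamma=\gamma(Q)$. Let $G=g/\gamma$. Since $Q$ and $Q_0$ have the same $(X,Z)$ and $(Y,Z)$ marginals,
$$\mathbb E_{Q_0}[G\mid X,Z]=\mathbb E_{Q_0}[G\mid Y,Z]=0.$$
Choose a version of $G$ such that $|G|\le B$ everywhere and $\int G(x,y,z)\,Q_{Y|Z=z}(\mathrm dy)=0$ for all $(x,z)$. With $\mathbf X^{(0)}=\mathbf X$, define
$$T_j=\frac1{\sqrt n}\sum_iG(X_i^{(j)},Y_i,Z_i),\qquad c_{jk}=\frac1n\sum_i\int G(X_i^{(j)},y,Z_i)\,G(X_i^{(k)},y,Z_i)\,Q_{Y|Z=Z_i}(\mathrm dy).$$
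By Lemma C.1 (2), $c_{jk}\to\mathbf 1\{j=k\}$ in probability for $j,k\in\{0,1,2\}$.

Let $\mathcal F$ be generated by $\mathbf X$, $\mathbf Z$ and the copies $\mathbf X^{(j)}$. Given $\mathcal F$, the $Y_i$ are independent with laws $\{1+\gamma G(X_i,y,Z_i)\}Q_{Y|Z=Z_i}(\mathrm dy)$. Hence
$$\mathbb E[T_j\mid\mathcal F]=\sqrt n\gamma\,c_{0j},\qquad \mathrm{Cov}(T_j,T_k\mid\mathcal F)=c_{jk}+O(\gamma+\gamma^2),\qquad\mathrm{Var}(T_j\mid\mathcal F)\le B^2 .$$

If $\mu=\infty$, Chebyshev's inequality gives $\mathbb P(T_1\ge T_0)\to0$. Then $\mathbb Ep_T\to0$, and the power tends to one.

If $\mu<\infty$, then $\gamma\to0$. The Lindeberg theorem, applied given $\mathcal F$, shows that $(T_0,T_1,T_2)$ converges in law to $N((\mu,0,0),I_3)$. We now use Hoeffding's argument [14] (see also [19, Chapter 15]). Given the data, $S$ and the hub, the variables $T_1,T_2,\dots$ are i.i.d. Put $F_n(x)=\mathbb P(T_1<x\mid\mathcal D_0,S,\text{hub})$. The joint limit gives $\mathbb EF_n(x)\to\Phi(x)$ and $\mathbb EF_n(x)^2\to\Phi(x)^2$. By monotonicity, $\sup_x|F_n(x)-\Phi(x)|\to0$ in probability. Since $M\to\infty$, it follows that $p_T=1-\Phi(T_0)+o_P(1)$. The power therefore tends to $\Phi(\mu-z_\alpha)$. $\square$

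### C.3 Proof of Corollary 3.1

The level follows from Theorem 3.2. For consistency we use two properties of the ball divergence [23]. First, $\Theta^2(F,F')\ge0$, with equality only if $F=F'$. Second, $\Theta^2(F,F')$ is the integral against $F^{\otimes4}\otimes F'^{\otimes4}$ of a bounded function that is continuous outside a Lebesgue null set.

*Consistency of $\hat\zeta_n$.* Under the stated conditions on the kernel and bandwidths, the kernel regression estimate is $L^2$-consistent for every law with a square integrable response [13, Theorem 5.1]. Apply this to indicators of rational boxes, noting that the weight of the first observation at its own location tends to zero in probability. It follows that $\tilde P_{X|Y_1,Z_1}$ and $\tilde P_{X|Z_1}$ converge weakly, in probability, to the true conditional laws. For any law with a Lebesgue density, bounded convergence then gives
$$\hat\zeta_n\to\mathbb E\,\Theta^2(P_{X|Y,Z},P_{X|Z})\quad\text{in }L^1.$$
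This limit is positive under an alternative $Q$ and zero under $Q_0$.

*Stability of $\hat\zeta_n$.* The ball divergence is Lipschitz in total variation. So changing $X_i$ changes $\hat\zeta_n$ by at most $C/n$ times the total weight that observation $i$ receives in the $2n$ weighted measures.

This total is bounded, as follows. Suppose $K\ge k_0>0$ on $[0,r_0]$. For either bandwidth $h_l$, cover the kernel's support around observation $i$ by a bounded number of sets of diameter $r_0h_l$. If one of these sets contains $n'$ observations, each of them gives observation $i$ weight at most $\|K\|_\infty/(k_0n')$. So each set contributes at most $\|K\|_\infty/k_0$.

*Conclusion.* An alternative with a Lebesgue density satisfies $Q\ll Q_0$. By Theorem 3.3 (1) and stability, $\hat\zeta_n(\mathcal D_1)\to0$ in probability. Since $M+1\ge1/\alpha$, Markov's inequality gives
$$\mathbb P(p_{\hat\zeta_n}>\alpha)\le(2/\alpha)\,\mathbb P\big(\hat\zeta_n(\mathcal D_1)\ge\hat\zeta_n(\mathcal D_0)\big)\to0.\qquad\square$$

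## D Proof of Theorem 4.1

The symbols $h$, $\delta$ and $\tau$ take new meanings in this section. Write $d=d_Z$. Choose $c>0$ so small that
$$\lambda(s)+c(2s+3)\le1/2$$
for both $(s,D)=(s_X,d_X+d)$ and $(s,D)=(s_Y,d_Y+d)$. Put $\tau=n^{-c}$ and $\rho=n^{-1/d-c}$.

For $x\in[0,1]^{d_X}$, let $\sigma(x)=1$ if $x_1\ge1/2$, and $\sigma(x)=-1$ otherwise. Let $\tilde x$ be obtained by replacing $x_1$ with $2x_1\bmod1$. For uniform $x$, the variables $\sigma(x)$ and $\tilde x$ are independent and uniform. We use the same notation for $y$.

### D.1 The Null Laws

We describe the construction for $X$, with $(s,D)=(s_X,d_X+d)$. Set
$$h=\begin{cases}1/\lfloor n^{1/D+c}\rfloor,&s>1,\\ 1/\lfloor1/\rho\rfloor,&s\le1,\end{cases}\qquad\delta=\tau(\tau h)^s.$$
Then $\delta\rho/h=\tau^{1+s}h^{s-1}\rho\ge\frac12n^{-\lambda(s)-c(2s+1)}$. Hence
$$\rho\le h,\qquad nh^D\le Cn^{-c},\qquad\delta\rho/h\ge n^{-1/2+c}.\tag{D.1}$$

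Partition the space of $v=(\tilde x,z)$ into cubes of side $h$, called the *$X$-grid*. In a cube $A$, use the coordinate $\xi=(v-v_A)/h\in[0,1]^D$. The *core* of $A$ is the set where $\xi\in[\tau,1-\tau]^D$. Let $\chi:[0,1]^D\to[0,1]$ be smooth, equal to one on $[\tau,1-\tau]^D$ and zero near the boundary, with derivatives of order $j$ bounded by $C_j\tau^{-j}$. For sign vectors $\theta_A\in\{\pm1\}^{D+1}$, define
$$p_\theta(x|z)=1+\delta\,\sigma(x)\,\chi(\xi)\,\langle\theta_A,(1,\xi)\rangle\qquad\text{when }(\tilde x,z)\in A.$$
This is a smooth conditional density with $|p_\theta-1|\le C\tau$. The derivatives of order $j$ of $\log p_\theta$ are bounded by $C_j\delta(\tau h)^{-j}$. Hence $\log p_\theta\in\mathcal H^s(C\tau)\subseteq\mathcal H^s(L)$.

Construct $p'_\theta(y|z)$ in the same way on a *$Y$-grid*, with separate signs, and let $\theta$ denote all the signs together. Let $P_\theta$ have density $p_\theta(x|z)\,p'_\theta(y|z)$, and put $\mathcal N_n=\{P_\theta\}$. Under $P_\theta$, the vector $(\tilde X,\tilde Y,Z)$ is uniform.

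### D.2 The Alternatives

Let $D'=d_X+d_Y+d$, $w=1/\lfloor n^{1/D'}\rfloor$ and $\varepsilon=n^{-1/2+c/8}$. Partition the space of $(\tilde x,\tilde y,z)$ into cubes $F$ of side $w$, called the *third grid*. Fix a nonzero smooth function $0\le\varphi\le1$ supported in the open unit cube, and let $\varphi_F$ be its rescaling to $F$. For signs $\eta_F\in\{\pm1\}$, define
$$\frac{\mathrm dQ_{\theta,\eta}}{\mathrm dP_\theta}=1+\varepsilon\sum_F\eta_F\psi_F,\qquad\psi_F=\frac{\sigma(x)\sigma(y)\,\varphi_F(\tilde x,\tilde y,z)}{p_\theta(x|z)\,p'_\theta(y|z)},$$
and put $\mathcal A_n=\{Q_{\theta,\eta}\}$.

The factors $\sigma(x)$ and $\sigma(y)$ integrate to zero, so $Q_{\theta,\eta}$ has the same $(X,Z)$ and $(Y,Z)$ marginals as $P_\theta$. Moreover, $\|g\|_\infty\le2\varepsilon$ and $\gamma^2\ge\frac12\varepsilon^2\int\varphi^2$. This proves part (1), with $c_0=c/10$.

Let $\bar Q_\theta$ be the average of $Q_{\theta,\eta}^n$ over $\eta$. The functions $\psi_F$ have disjoint supports and mean zero under $P_\theta$, and $a_F=\mathbb E_{P_\theta}\psi_F^2\le C/n$. There are at most $n$ cubes. The standard second moment computation [16] gives
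$$1+\chi^2(\bar Q_\theta\,\|\,P_\theta^n)=\mathbb E_{\eta,\eta'}\Big(1+\varepsilon^2\sum_F\eta_F\eta_F'a_F\Big)^n\le\prod_F\cosh(n\varepsilon^2a_F)\le e^{Cn\varepsilon^4}.$$
Since $n\varepsilon^4\to0$,
$$\max_\theta\mathrm{TV}(\bar Q_\theta,P_\theta^n)\to0.\tag{D.2}$$

### D.3 Comparing Posteriors

Give $\theta$ and $\eta$ uniform priors. For an arbitrary data set $\mathcal D$, let $\mu_{\mathcal D}$ be the posterior of $\theta$ in the model $\{P_\theta\}$. Let $\mu'_{\theta,\mathcal D}$ be the posterior of $\eta$ in the model $\{Q_{\theta,\eta}\}$ with $\theta$ fixed. Both are product measures over cubes. Define the affinity
$$\mathrm{Aff}(\mathcal D,\mathcal D')=\sum_\theta\sqrt{\mu_{\mathcal D}(\theta)\,\mu_{\mathcal D'}(\theta)}.$$

Call an observation *regular* if two conditions hold:

- In both the $X$-grid and the $Y$-grid, it is alone in its cube and lies in the core.
- No other observation has a $Z$-value within distance $2\rho$ of its own.

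Call a data set *typical* if at most $n^{1-c/2}$ of its observations are irregular, and every cube of the third grid contains at most $\log n$ of them.

Under $P_\theta$, (D.1) shows that an observation is irregular with probability at most $Cn^{-c}$. Also, a given cube of the third grid contains more than $\log n$ observations with probability at most $(C/\log n)^{\log n}$. By Markov's inequality and a union bound, $\mathcal D_0$ is typical with probability tending to one, uniformly in $\theta$.

**Lemma D.1.** *If $\mathcal D$ and $\mathcal D'$ are typical and $\mathrm{Aff}(\mathcal D,\mathcal D')\ge1/n$, then for every $\theta$,*
$$\mathrm{TV}(\mu'_{\theta,\mathcal D},\mu'_{\theta,\mathcal D'})^2\le Cn^{-c/4}\log n .$$

*Proof.* We first match most observations of $\mathcal D$ to nearby observations of $\mathcal D'$.

Discard the irregular observations of $\mathcal D$. Discard also those whose cube in the $X$-grid or the $Y$-grid contains an irregular observation of $\mathcal D'$. Since regular observations occupy distinct cubes, at most $3n^{1-c/2}$ are discarded in all.

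Consider a remaining observation, and its cube $A$ in the $X$-grid. Under $\mu_{\mathcal D}$, the density of $\theta_A$ relative to the uniform law is $1+\delta\langle\theta_A,a\rangle$, where $a=\sigma(x)(1,\xi)$. The data set $\mathcal D'$ has either no observation in $A$ or a single regular one. So under $\mu_{\mathcal D'}$ the density is $1+\delta\langle\theta_A,a'\rangle$, where $a'=0$ or $a'=\sigma(x')(1,\xi')$. Both densities are at most $2$. Hence their affinity is at most
$$1-\tfrac1{16}\,\mathbb E\big(\delta\langle\theta_A,a-a'\rangle\big)^2=1-\tfrac1{16}\,\delta^2\|a-a'\|^2,$$
where the expectation is over uniform $\theta_A$.

Say that the observation has an *$X$-partner* if $\mathcal D'$ has an observation in $A$ with $\sigma(x')=\sigma(x)$ and $\|(\tilde x',z')-(\tilde x,z)\|\le\rho$. If it has none, then $\|a-a'\|\ge\rho/h$. By (D.1), the cube then contributes a factor at most $\exp(-n^{-1+2c}/16)$ to the affinity. The same holds for $Y$-partners. The affinity is a product over cubes and is at least $1/n$. So at most $16n^{1-2c}\log n$ of the remaining observations lack one of the two partners.

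When both partners exist, they are regular and their $Z$-values are within $2\rho$ of each other. They are therefore the same observation. Distinct observations of $\mathcal D$ have distinct partners, since their cubes are distinct. We have thus matched all but $Cn^{1-c/2}$ observations of each data set. Matched observations $O$ and $O'$ have the same signs $\sigma(x),\sigma(y)$, and their vectors $(\tilde x,\tilde y,z)$ are within $2\rho$.

Now $\rho/w\le n^{-c}$, $|p_\theta p'_\theta-1|\le C\tau$, and each $\varphi_F$ is $(C/w)$-Lipschitz. So matched observations satisfy
$$\sum_F|\psi_F(O)-\psi_F(O')|\le Cn^{-c}.$$
The posterior log-odds of $\eta_F$ is
$$H_F(\mathcal D)=\sum_{O\in\mathcal D}\log\frac{1+\varepsilon\psi_F(O)}{1-\varepsilon\psi_F(O)} .$$
Each unmatched observation contributes at most $C\varepsilon$, and to only one cube. Therefore
$$\sum_F|H_F(\mathcal D)-H_F(\mathcal D')|\le C\varepsilon n^{1-c/2},\qquad\max_F|H_F(\mathcal D)-H_F(\mathcal D')|\le C\varepsilon\log n,$$
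where the second bound uses typicality. Two Bernoulli laws whose log-odds differ by $H$ have Kullback–Leibler divergence at most $H^2/8$. The divergence between the two posteriors is thus at most $C\varepsilon^2n^{1-c/2}\log n=Cn^{-c/4}\log n$. Pinsker's inequality completes the proof. $\square$

### D.4 Completing the Proof

Fix a resampler and arbitrary statistics $T_{\theta,\eta}$. After a strictly increasing transformation, we may assume that they take values in $(0,1)$. It suffices to show that
$$\mathop{\mathrm{avg}}_{\theta,\eta}\ \mathbb P_{Q_{\theta,\eta}}(p_{T_{\theta,\eta}}\le\alpha)\le\max_\theta\sup_T\mathbb P_{P_\theta}(p_T\le\alpha+\vartheta)+o(1),\tag{D.3}$$
with an $o(1)$ term that does not depend on these choices. We do this by building a single statistic that rejects under the null.

*A common draw from all the posteriors.* We use correlated sampling, as in [18]. Let $\{\Gamma_\eta\}$ be i.i.d. standard exponential variables, and set
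$$\hat\eta_\theta(\mathcal D)=\arg\min_\eta\ \Gamma_\eta/\mu'_{\theta,\mathcal D}(\eta).$$
Then $\hat\eta_\theta(\mathcal D)$ has law $\mu'_{\theta,\mathcal D}$. For two positive probability vectors $q$ and $q'$, the corresponding minimizers both equal $\eta$ with probability
$$\Big[\sum_{\eta'}\max\Big\{\frac{q(\eta')}{q(\eta)},\frac{q'(\eta')}{q'(\eta)}\Big\}\Big]^{-1}\ge\frac{\min\{q(\eta),q'(\eta)\}}{1+\mathrm{TV}(q,q')}.$$
Summing over $\eta$ gives
$$\mathbb P\big(\hat\eta_\theta(\mathcal D)\ne\hat\eta_\theta(\mathcal D')\big)\le2\,\mathrm{TV}(\mu'_{\theta,\mathcal D},\mu'_{\theta,\mathcal D'}).\tag{D.4}$$

*The null experiment.* Draw $\theta$ uniformly, draw $\mathcal D_0\sim P_\theta^n$, and run the resampler. Independently, draw $\{\Gamma_\eta\}$ and a uniform variable $U$ on $[0,1]$. Let $\hat\eta=\hat\eta_\theta(\mathcal D_0)$. Let $p^\circ$ be the $p$-value obtained by applying the single statistic $T_{\theta,\hat\eta}$ to the data and to all the copies.

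Compare this with the experiment on the left of (D.3). There $\mathcal D_0$ has law $\bar Q_\theta$ given $\theta$. Given $(\theta,\mathcal D_0)$, the vector $\eta$ has law $\mu'_{\theta,\mathcal D_0}$ and is independent of the copies. The two experiments thus differ only in the law of $\mathcal D_0$ given $\theta$. By (D.2), the left side of (D.3) is at most
$$\mathbb P(p^\circ\le\alpha)+o(1).\tag{D.5}$$

*The statistic.* For typical $\mathcal D$, define
$$T^*(\mathcal D)=\Big\lfloor\frac{\log\mu_{\mathcal D}(\theta)}{\log n}+U\Big\rfloor+T_{\theta,\hat\eta_\theta(\mathcal D)}(\mathcal D).$$
These values are bounded for fixed $n$. On atypical data sets, let $T^*$ be a constant smaller than all of them. For fixed $(\theta,U,\Gamma)$ this is an ordinary statistic. Consequently,
$$\mathbb P(p_{T^*}\le\alpha+\vartheta)\le\max_\theta\sup_T\mathbb P_{P_\theta}(p_T\le\alpha+\vartheta).\tag{D.6}$$

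Call copy $j$ *bad* if $T^*(\mathcal D_j)\ge T^*(\mathcal D_0)$ but $T_{\theta,\hat\eta}(\mathcal D_j)<T_{\theta,\hat\eta}(\mathcal D_0)$. We show that this has probability $o(1)$, uniformly in $j$ and in the resampler.

Put $\Lambda=\log\mu_{\mathcal D_0}(\theta)-\log\mu_{\mathcal D_j}(\theta)$. The resampler sees only $\mathcal D_0$, so $\theta$ has law $\mu_{\mathcal D_0}$ given $(\mathcal D_0,\mathcal D_j)$. Therefore
$$\mathbb E[e^{-\Lambda}\mid\mathcal D_0,\mathcal D_j]=1,\qquad\mathbb E[e^{-\Lambda/2}\mid\mathcal D_0,\mathcal D_j]=\mathrm{Aff}(\mathcal D_0,\mathcal D_j).$$
The data set $\mathcal D_0$ is atypical with probability $o(1)$. If $\mathcal D_0$ is typical and copy $j$ is bad, then $\mathcal D_j$ is typical too, and one of the following events occurs.

1. The integer part of $T^*(\mathcal D_j)$ exceeds that of $T^*(\mathcal D_0)$. Averaging over $U$, this has probability at most $\mathbb E\max(-\Lambda,0)/\log n\le\mathbb Ee^{-\Lambda}/\log n=1/\log n$.

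2. The integer parts agree and $\mathrm{Aff}(\mathcal D_0,\mathcal D_j)<1/n$. Agreement implies $\Lambda<\log n$. By Markov's inequality applied to $e^{-\Lambda/2}$, this has probability at most $n^{1/2}\cdot n^{-1}$.

3. The integer parts agree, $\mathrm{Aff}(\mathcal D_0,\mathcal D_j)\ge1/n$, and $\hat\eta_\theta(\mathcal D_j)\ne\hat\eta$. Since $\Gamma$ is independent of $(\theta,\mathcal D_0,\mathcal D_j)$, this has probability $o(1)$ by Lemma D.1 and (D.4).

This proves the claim. Finally,
$$p_{T^*}\le p^\circ+\frac{\#\{\text{bad copies}\}}{M+1},$$
and the last term has expectation $o(1)$. By Markov's inequality,
$$\mathbb P(p^\circ\le\alpha)\le\mathbb P(p_{T^*}\le\alpha+\vartheta)+o(1).$$
Together with (D.5) and (D.6), this gives (D.3). $\square$

## E Proof of Proposition 4.1

Let $G=g/\gamma(Q)$, chosen so that $|G|\le B$ everywhere. Partition $[0,1]^{d_Z}$ into equal cubes of side $1/\lfloor n^{1/d_Z}\rfloor$. Let $\mathsf K(z,z')$ be the kernel of the $L^2$ projection onto piecewise polynomials of degree $\lceil s\rceil-1$ on this partition. It vanishes unless $z$ and $z'$ share a cube, and $|\mathsf K|\le Cn$. Define
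$$U_n=\frac1{n(n-1)}\sum_{i\ne j}\big\{G(X_i,Y_i,Z_i)-\mathsf K(Z_i,Z_j)\,G(X_j,Y_i,Z_i)\big\}.$$

Let $P\in\mathcal U$. The function $p(x|\cdot)$ is $s$-Hölder uniformly in $x$, so
$$\int\mathsf K(z,z')\,p(x|z')\,\mathrm dz'=p(x|z)+O(n^{-s/d_Z}).$$
Writing $P_0$ for the conditionally independent law with the same $(X,Z)$ and $(Y,Z)$ marginals as $P$, we obtain
$$\mathbb E_PU_n=\mathbb E_PG-\mathbb E_{P_0}G+o(n^{-1/2}).$$
The main term is zero under $H_0$, and equals $\gamma(Q)$ when $P=Q$.

The first-order projections of the summand are bounded, and its second moment is at most $Cn$. Hence $\mathrm{Var}_P(U_n)\le C/n$. Reject when $U_n>C_\alpha n^{-1/2}$, with $C_\alpha$ sufficiently large. Chebyshev's inequality gives both error bounds. $\square$
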